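\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\lo}{\rightarrow}
\newcommand{\black}{{\blacksquare}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\mdim}{{\rm mdim}\,}
\newcommand{\ord}{{\rm ord}}
\newcommand{\gp}{{\rm gp}}

\begin{document}

\title{\bf An embedding theorem for shifts over arbitrary ANR alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a compact ANR in which any two singular cells whose dimensions add up to less than $c$ can be made disjoint by an arbitrarily small move. We prove that every action of $\z$, or of any countable locally virtually nilpotent group $G$, of dynamical dimension less than $c/2$ embeds equivariantly in the shift $K^G$. This contains the embedding theorems of Gutman--Tsukamoto, Gutman--Qiao--Tsukamoto and Shi for cubes, and that of Levin for superdendrites. For $\z$-actions we also find the optimal constant for every product of a polyhedron and superdendrites. For a polyhedron it is half the dimension, whatever the singularities.
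\\
{\bf Math. Subj. Class.:} 37B05 (54F45, 54C55)
\end{abstract}

\section{Introduction}

Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a countable group whose finitely generated subgroups are virtually nilpotent, let $(X,G)$ be a dynamical system on a compact metric space, and let $K$ be a compact metric ANR. If
$$\dim (X,G)<\frac{\gp K}{2},$$
then for almost every map $f:X\lo K$ the induced map $f^G:X\lo K^G$, $f^G(x)=(f(gx))_{g\in G}$, is an embedding.
\end{theorem}

Maps are continuous, and ``almost every'' refers to a dense $G_\delta$ set in the uniform topology. The space $K$ has the {\bf disjoint $(a,b)$-cells property} if any two maps $[0,1]^a\lo K$ and $[0,1]^b\lo K$ can be approximated by maps with disjoint images; see \cite{banakh-valov,bowers}. We write $\gp K$ for the least value of $a+b$ for which this property fails, and $\gp K=\infty$ if it never fails.

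The number $\dim(X,G)$ is Meyerovitch's dynamical dimension \cite{meyerovitch}:
$$\dim(X,G)=\sup_{\cal U}\ \inf_{{\cal V}\succ{\cal U}}\ \sup_\mu\int_X \ord({\cal V},x)\,d\mu(x).$$
Here $\cal U$ and $\cal V$ are finite open covers with $\cal V$ refining $\cal U$, $\mu$ is an invariant probability measure, and $\ord({\cal V},x)+1$ is the number of elements of $\cal V$ containing $x$. It equals the mean dimension $\mdim X$ for systems with the uniform Rokhlin property \cite[Theorem 9.2]{meyerovitch}, in particular for infinite minimal $\z$-systems and for $\z^n$-systems with the marker property. For general systems mean dimension cannot replace it in Theorem \ref{main} \cite{dranishnikov-levin}.

By general position $\gp[0,1]^N\geq N$. For cubes, Theorem \ref{main} therefore gives the theorems of Gutman and Tsukamoto for minimal systems \cite{gutman-tsukamoto}, of Gutman, Qiao and Tsukamoto for $\z^n$-systems with the marker property \cite{gqt}, and of Shi for all $\z$-systems \cite{shi}. Their proofs use signal analysis or generic convolution operators, which need a linear alphabet.

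Let $\D$ be a superdendrite, that is, a dendrite with a dense set of end-points. It is a one-dimensional AR that embeds in the plane. Levin \cite{levin} proved that a minimal $\z$-system with $\mdim X<k$ embeds in $(\D^k)^\z$, so the factor $1/2$ disappears for this alphabet. We have $\gp\,\D^k\geq 2k$ by Proposition \ref{prop-product}. Thus Theorem \ref{main} contains Levin's theorem, removes minimality from it, and derives it and the cubical theorems from one property of the alphabet.

It is natural to ask whether a finite tree, or some other singular polyhedron, can also improve on the constant for the cube. The obstruction of Lindenstrauss and Tsukamoto \cite{lindenstrauss-tsukamoto} does not exclude this, since for the triod it gives the same bound as for the square. The answer is negative.

\begin{theorem}\label{sum}
Let $N\geq1$ be an integer and $d>N/2$. There is a minimal system $(X,\z)$ with $\mdim X<d$ that admits no equivariant embedding in $K^\z$ for any compact metric space $K$ which is a countable union of closed sets embeddable in $\re^N$.
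\end{theorem}

\begin{corollary}\label{cor}
Let $P$ be a non-empty compact polyhedron, $k\geq0$ and $N=\dim P+2k\geq1$. Every $\z$-system of dynamical dimension less than $N/2$ embeds in $(P\times\D^k)^\z$. The constant $N/2$ cannot be increased, even for minimal systems.
\end{corollary}

Indeed, $P\times \D^k$ contains $[0,1]^{\dim P}\times\D^k$, for which $\gp\geq N$. It is also a finite union of products of a simplex with $\D^k$, and these embed in $\re^N$.

We do not prove Theorem \ref{main} for all amenable groups, and we do not know whether $\gp K/2$ is the optimal constant for generic embedding for every ANR $K$. For cubical alphabets, free actions of general amenable groups with the uniform Rokhlin property and comparison are treated in \cite{naryshkin,gutman-liu}.

The proof of Theorem \ref{main} starts, as in \cite{levin}, from the Kolmogorov--Ostrand technique \cite{ostrand}, but it uses no markers. In the proof of Theorem \ref{sum}, the minimal system is built by the method of \cite{lindenstrauss-weiss}, and the final use of the Borsuk--Ulam theorem follows \cite{lindenstrauss-tsukamoto}.

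\section{Preliminaries}

A compact metric ANR $K$ is a neighborhood retract of the Hilbert cube. We use two standard consequences.
\begin{itemize}
\item[(A)] Let $f:Y\lo K$ be a map of a compact metric space and $\delta>0$. A map of a closed subset of $Y$ to $K$ that is close enough to $f$ extends to a map $\delta$-close to $f$.
\item[(B)] For such $f$ and $\delta$, and every fine enough finite open cover $\cal V$ of $Y$, there is a map $\psi_0$ from the nerve of $\cal V$ to $K$ with $\dist(\psi_0(p),f(y))<\delta$ whenever $p$ lies in the simplex spanned by the elements of $\cal V$ containing $y$.
\end{itemize}

By a {\bf complex} we mean a finite product of finite simplicial complexes. Its cells are the products of closed simplexes. The {\bf carrier} of a point is the smallest cell containing it.

\begin{proposition}\label{prop-cells}
Let $\Pi$ be a complex and $K$ a compact metric ANR. Every map $\Pi\lo K$ can be approximated by a map under which any two disjoint cells $\sigma,\tau$ with $\dim\sigma+\dim\tau<\gp K$ have disjoint images.
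\end{proposition}
{\bf Proof.} For one pair of cells the condition is open, and it is dense by the definition of $\gp K$ and (A). There are finitely many pairs. $\black$

\medskip
The next statement is derived in \cite{levin} from a theorem of Sternfeld \cite{sternfeld}.

\begin{proposition}\label{prop-levin}
{\rm (\cite[Proposition 2.2]{levin})}
Given a map $f$ from a compact metric space $Y$ to $\D$ and $\alpha>0$, there is $\beta>0$ with the following property. For any finitely many disjoint non-empty closed subsets of $Y$ of diameter less than $\beta$, some map $Y\lo\D$ that is $\alpha$-close to $f$ has each of these sets as a fiber.
\end{proposition}

Product rules like the following one go back to Bowers \cite{bowers}; see also \cite{banakh-valov}.

\begin{proposition}\label{prop-product}
For every compact metric ANR $K$ we have $\gp(K\times\D)\geq\gp K+2$. In particular $\gp([0,1]^l\times\D^k)\geq l+2k$.
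\end{proposition}
{\bf Proof.} Let $Y$ be the disjoint union of an $a$-cell $A$ and a $b$-cell $B$, where $a+b<\gp K+2$. Let $(f_1,f_2):Y\lo K\times\D$ be a map and $\alpha>0$. Take $\beta$ from Proposition \ref{prop-levin} for $f_2$, and triangulate $Y$ with mesh less than $\beta$.

By Proposition \ref{prop-cells} there is a map $\psi_1$, $\alpha$-close to $f_1$, under which the $(a-1)$-skeleton of $A$ and the $(b-1)$-skeleton of $B$ have disjoint images. The same holds for some open neighborhoods $O_A\subset A$ and $O_B\subset B$ of these skeleta. The parts of the top-dimensional simplexes of $A$ and $B$ that lie outside $O_A\cup O_B$ are disjoint closed sets. Choose $\psi_2$, $\alpha$-close to $f_2$, having the non-empty ones as fibers. If $x\in A$, $y\in B$ and $\psi_2(x)=\psi_2(y)$, then $x\in O_A$ and $y\in O_B$, so $\psi_1(x)\neq\psi_1(y)$. $\black$

\medskip
Let $\phi=(\phi_1,\dots,\phi_q)$ be a map from $X$ to a finite simplicial complex $\cal N$, written in barycentric coordinates. Let $\Lambda(x)$ be the set of $i$ such that $x$ is in the closure of $\{\phi_i>0\}$, and put $\kappa_\phi(x)=|\Lambda(x)|-1$. This function is upper semicontinuous. The following version of the Kolmogorov--Ostrand construction distributes it among any number of maps.

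\begin{proposition}\label{prop-split}
For every finite set $S$ there are maps $\phi^s:X\lo\cal N$ and upper semicontinuous functions $\kappa^s:X\lo\{0,1,2,\dots\}$, $s\in S$, such that for every $x\in X$:

{\rm (i)} the carrier of $\phi^s(x)$ is a face of the carrier of $\phi(x)$ and has dimension at most $\kappa^s(x)$;

{\rm (ii)} $\sum_{s\in S}\kappa^s(x)\leq\kappa_\phi(x)$.
\end{proposition}
{\bf Proof.} Choose disjoint non-degenerate closed intervals $J_s\subset(0,1)$, and let
$$I_i(x)=[\phi_1(x)+\dots+\phi_{i-1}(x),\ \phi_1(x)+\dots+\phi_i(x)].$$
Define $\phi^s_i(x)$ as the length of $I_i(x)\cap J_s$ divided by the length of $J_s$. Let $\kappa^s(x)+1$ be the number of $i\in\Lambda(x)$ for which $I_i(x)$ meets $J_s$. Both conditions on $x$ are closed, so $\kappa^s$ is upper semicontinuous, and (i) is clear.

The intervals $I_i(x)$, $i\in\Lambda(x)$, follow one another and cover $[0,1]$. They have $\kappa_\phi(x)$ junction points, counted with multiplicity, and $\kappa^s(x)$ is the number of these that lie in $J_s$. This gives (ii). $\black$

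\medskip
We also need a standard estimate of orbit sums; compare \cite{shi} for $G=\z$.

\begin{proposition}\label{prop-count}
Let $u:X\lo[0,\infty)$ be a function and $a>0$.

{\rm (i)} Suppose that $B\subset G$ is finite and non-empty and $\sum_{b\in B}u(bx)\leq a|B|$ for all $x$. Then $\sum_{g\in F}u(gx)\leq a|B^{-1}F|$ for all $x$ and all finite $F\subset G$.

{\rm (ii)} Such a set $B$ exists if $G$ is amenable, $u$ is upper semicontinuous, and $\int u\,d\mu<a$ for every invariant probability measure $\mu$.
\end{proposition}
{\bf Proof.} Writing $g=b(b^{-1}g)$ we get
$$|B|\sum_{g\in F}u(gx)\leq\sum_{h\in B^{-1}F}\ \sum_{b\in B}u(bhx)\leq a|B||B^{-1}F|,$$
which is (i). If (ii) fails, there are F{\o}lner sets $F_n$ and points $x_n$ such that the average of $u(gx_n)$ over $g\in F_n$ exceeds $a$. A weak limit $\mu$ of the corresponding empirical measures is invariant, and $\int u\,d\mu\geq a$ by upper semicontinuity. $\black$

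\section{Proof of Theorem \ref{main}}

Fix a map $f:X\lo K$ and $\delta,\epsilon>0$. We will find a map $\psi$, $\delta$-close to $f$, such that $\psi^G(x)\neq\psi^G(y)$ whenever $\dist(x,y)\geq\epsilon$. By compactness, the maps with this property form an open set. The theorem then follows from Baire's theorem, applied with $\epsilon=1,1/2,1/3,\dots$

Choose an integer $c$ and a number $d$ with $\dim(X,G)<d<c/2$ and $c\leq\gp K$, and put $\gamma=(c/2-d)/2$. Take an open cover ${\cal V}=\{V_1,\dots,V_q\}$ of mesh less than $\epsilon$ such that $\int\ord({\cal V},x)\,d\mu<d$ for all invariant $\mu$. We take it so fine that (B) gives a map $\psi_0:{\cal N}\lo K$ of its nerve, for $f$ and $\delta/2$.

Let $\phi:X\lo\cal N$ be given by a partition of unity whose closed supports lie in the sets $V_i$, and put $\kappa=\kappa_\phi$. Then $\kappa(x)\leq\ord({\cal V},x)$. Moreover, $\phi(x)$ and $\phi(y)$ have disjoint carriers whenever $\dist(x,y)\geq\epsilon$.

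The group $G$ is amenable. By Proposition \ref{prop-count} there is a finite symmetric set $B\subset G$ containing the identity such that
\begin{equation}\label{e1}
\sum_{g\in F}\kappa(gx)\leq d\,|BF|\qquad\mbox{for all $x\in X$ and all finite $F\subset G$.}
\end{equation}

\medskip
{\bf The case $G=\z$.} We treat this case first, since it is short and shows the idea. Let $T$ be the generator. By (\ref{e1}) there is $M$ with $\sum_{t=0}^M\kappa(T^tx)<c(M+1)/2$ for all $x$. Apply Proposition \ref{prop-split} with $S=\{0,\dots,M\}$. For $0\leq n\leq M$ put
$$\Phi_n(x)=(\phi^0(x),\phi^1(T^{-1}x),\dots,\phi^n(T^{-n}x))\in{\cal N}^{n+1},\qquad L_n(x)=\sum_{s=0}^n\kappa^s(T^{-s}x).$$
The carrier of $\Phi_n(x)$ has dimension at most $L_n(x)$, and
$$\sum_{n=0}^M L_n(T^nx)\leq\sum_{t=0}^M\kappa(T^tx)<c(M+1)/2 .$$

Apply Proposition \ref{prop-cells} successively on ${\cal N},{\cal N}^2,\dots,{\cal N}^{M+1}$. Start from $\psi_0$, and at each later step start from the previous map composed with the projection. Make each perturbation so small that it preserves the disjointness obtained earlier, and keep the total change below $\delta/2$. Let $\psi$ be the last map composed with $\Phi_M$. It is $\delta$-close to $f$.

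If $\dist(x,y)\geq\epsilon$, then $L_n(T^nx)+L_n(T^ny)<c$ for some $n$. The last coordinates of $\Phi_n(T^nx)$ and $\Phi_n(T^ny)$ are $\phi^n(x)$ and $\phi^n(y)$. Hence the carriers of these two points are disjoint cells of total dimension less than $c$, and $\psi(T^nx)\neq\psi(T^ny)$.

\medskip
{\bf The general case.} There is now no order along which to add coordinates, so we add them in blocks of increasing size. Call the sets $B^r$, $r\geq 0$, {\bf balls}. The group generated by $B$ is virtually nilpotent, so $|B^r|$ lies between two positive constant multiples of a fixed power of $r$ for $r\geq1$ \cite{bass}. Hence there is $C$ with $|W^3|\leq C|W|$ for every ball $W$. Also, for every $s$ the ratio $|B^{r+s}|/|B^r|$ has lower limit $1$ as $r\to\infty$.

Choose $\eta>0$ and an integer $m\geq 1$ with
$$q\eta C<\gamma,\qquad \frac{4d}{\gamma m}\leq\eta .$$
Let $W_0=\{1\}$, and choose balls $W_1\subset\dots\subset W_m$ so that
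\begin{equation}\label{e2}
d\,|BW_{j-1}W_j|\leq(d+\gamma)|W_j| .
\end{equation}
Apply Proposition \ref{prop-split} to $\phi$ with $S=\{(j,w):0\leq j\leq m,\ w\in W_j\}$. Put
\begin{equation}\label{e3}
\ell_j(x)=\sum_{w\in W_j}\kappa^{j,w}(wx),\qquad L_j=\ell_0+\dots+\ell_j,\qquad
\bar\ell_j(x)=\frac1{|W_j|}\sum_{g\in W_j}\ell_j(gx).
\end{equation}
By Proposition \ref{prop-split}(ii) and (\ref{e1}), for $j\leq m$ and finite $F\subset G$,
\begin{equation}\label{e4}
\sum_{g\in F}L_j(gx)\leq\sum_{h\in W_jF}\kappa(hx)\leq d\,|BW_jF| .
\end{equation}
Say that a level $j\geq1$ is {\bf light} at $x$ if $\bar\ell_j(x)<\gamma$. By (\ref{e4}) for $L_{j-1}$ and by (\ref{e2}),
\begin{equation}\label{e5}
\frac1{|W_j|}\sum_{g\in W_j}L_j(gx)<d+2\gamma=\frac c2\qquad\mbox{if $j$ is light at $x$.}
\end{equation}

Consider the closed set
$$Z=\{x\in X:\bar\ell_1(x)+\dots+\bar\ell_m(x)\geq\gamma m/2\}.$$
At a point outside $Z$, more than half of the levels $1,\dots,m$ are light. We claim that orbits meet $Z$ rarely. Fix a ball $F$ with $|BW_mW_mF|\leq2|F|$. By (\ref{e4}),
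$$\sum_{g\in F}\sum_{j=1}^m\bar\ell_j(gx)\leq\sum_{h\in W_mF}L_m(hx)\leq2d\,|F| .$$
So for every $x$, at most $\eta|F|$ elements $g\in F$ satisfy $gx\in Z$. Equivalently, any collection of more than $\eta|F|$ of the sets $g^{-1}Z$, $g\in F$, has empty intersection. By compactness the same holds for a closed neighborhood $Z'$ of $Z$. Proposition \ref{prop-count}(i) gives
\begin{equation}\label{e6}
|\{h\in E:hx\in Z'\}|\leq\eta\,|FE|\qquad\mbox{for all $x\in X$ and all finite $E\subset G$.}
\end{equation}

We add one more level to deal with $Z$. Let ${\cal N}^+$ be the cone over $\cal N$. Take a map $\chi:X\lo[0,1]$ that equals $1$ on $Z$ and has closed support in $Z'$, and define
$$\phi'=(1-\chi,\chi\phi_1,\dots,\chi\phi_q):X\lo{\cal N}^+,$$
where the first coordinate corresponds to the vertex of the cone. Then $\kappa_{\phi'}\leq q$ on $Z'$, and $\kappa_{\phi'}=0$ outside $Z'$.

Choose a ball $W=W_{m+1}\supset F\cup W_m$ satisfying (\ref{e2}) for $j=m+1$. Apply Proposition \ref{prop-split} to $\phi'$ to get $\phi^{m+1,w}$ and $\kappa^{m+1,w}$, $w\in W$, and use the definitions (\ref{e3}) for $j=m+1$. Then (\ref{e5}) holds for $j=m+1$ as well. By (\ref{e6}),
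$$\sum_{g\in W}\ell_{m+1}(gx)\leq\sum_{h\in W^2}\kappa_{\phi'}(hx)\leq q\eta\,|FW^2|\leq q\eta C\,|W|<\gamma|W| .$$
Thus the level $m+1$ is light at every point.

Define complexes $\Pi_j$ and maps $\Phi_j:X\lo\Pi_j$ by $\Pi_0=\cal N$, $\Phi_0=\phi^{0,1}$, and
$$\Pi_j=\Pi_{j-1}\times({\cal N}^+)^{W_j},\qquad \Phi_j(x)=\big(\Phi_{j-1}(x),(\phi^{j,w}(wx))_{w\in W_j}\big)$$
for $1\leq j\leq m+1$. The carrier of $\Phi_j(x)$ has dimension at most $L_j(x)$. By Proposition \ref{prop-split}(i), the map $\psi_0\circ\Phi_0$ is $\delta/2$-close to $f$.

For $j=1,\dots,m+1$ in turn, use Proposition \ref{prop-cells} to approximate $\psi_{j-1}$, composed with the projection $\Pi_j\lo\Pi_{j-1}$, by a map $\psi_j:\Pi_j\lo K$. There is $\delta_j>0$ such that any two disjoint cells of $\Pi_j$ of total dimension less than $c$ have $\psi_j$-images more than $2\delta_j$ apart. We make the later approximations so close that
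$$\psi=\psi_{m+1}\circ\Phi_{m+1}$$
is $\delta_j$-close to $\psi_j\circ\Phi_j$ for every $j\geq1$, and $\delta/2$-close to $\psi_0\circ\Phi_0$. In particular $\psi$ is $\delta$-close to $f$.

Let $\dist(x,y)\geq\epsilon$. We claim that some level $j$ is light at both $x$ and $y$, and is such that $\phi^{j,w}(x)$ and $\phi^{j,w}(y)$ have disjoint carriers for all $w\in W_j$. If neither point is in $Z$, some $j\leq m$ is light at both, and the carriers are disjoint because those of $\phi(x)$ and $\phi(y)$ are. If, say, $x\in Z$, take $j=m+1$. Then $\phi'(x)=\phi(x)$, while $\phi'(y)$ lies in the cone over the carrier of $\phi(y)$, so the carriers are again disjoint.

By (\ref{e5}) there is $g\in W_j$ with $L_j(gx)+L_j(gy)<c$. Since $W_j$ is symmetric, $w=g^{-1}$ belongs to $W_j$. The coordinates of $\Phi_j(gx)$ and $\Phi_j(gy)$ with index $(j,w)$ are $\phi^{j,w}(x)$ and $\phi^{j,w}(y)$. Hence the carriers of $\Phi_j(gx)$ and $\Phi_j(gy)$ are disjoint cells of total dimension less than $c$. Their $\psi_j$-images are more than $2\delta_j$ apart, and therefore $\psi(gx)\neq\psi(gy)$. $\black$

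\section{Proof of Theorem \ref{sum}}

We construct a minimal system with many free coordinates. Given an embedding, a Baire category argument on invariant measures shows that, along suitable orbits and all their small perturbations, the embedding takes most of its values near a single compact set embeddable in $\re^N$. This will contradict the Borsuk--Ulam theorem.

\medskip
{\bf The system.} Choose an integer $k>N/2$ and a number $\alpha<1$ with $N/2<k\alpha<d$. Give $\D^k$ the maximum metric. Consider finite words whose letters are points of $\D^k$ or the symbol $*$. A {\bf filling} of a word is obtained by replacing each $*$ with a point of $\D^k$.

Let $w_1$ be a word in which the proportion $\alpha_1$ of stars satisfies $\alpha<\alpha_1<d/k$. Let $w_{j+1}$ consist of $r_j\geq3$ copies of $w_j$, followed by finitely many fillings of $w_jw_j$ that form a $1/j$-net in the set of all fillings of $w_jw_j$. We take $r_j$ so large that the proportion of stars in $w_{j+1}$ is still greater than $\alpha$. Let $X_j\subset(\D^k)^\z$ be the set of all concatenations of fillings of $w_j$. These are decreasing closed sets, invariant under the shift $T$. Put $X=\bigcap_jX_j$.

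A block of length $|w_j|$ in a point of $X$ is part of a filling of $w_jw_j$. It is therefore $1/j$-close to a block of any other point of $X$, and so $X$ is minimal. The projection of $X_1$ to $n$ consecutive coordinates is a finite union of closed sets of dimension at most $k(\alpha_1n+|w_1|)$. Hence $\mdim X\leq k\alpha_1<d$.

Let $\Omega$ be the set of pairs $(\omega,x)\in\{0,1\}^\z\times X$ with the following property: every $x'\in(\D^k)^\z$ that agrees with $x$ on $\{t:\omega_t=0\}$ belongs to $X$. This set is closed and shift invariant. Let $\cal M$ be the compact set of invariant probability measures on $\Omega$ with $\int\omega_0\,d\mu\geq\alpha$.

The set $\cal M$ is not empty. Indeed, identifying each $w_j$ with its second copy in $w_{j+1}$ produces a two-sided infinite word, all of whose fillings lie in $X$. Take one filling $x$ and let $\omega$ mark the stars. Then $(\omega,x)\in\Omega$, and any weak limit of its empirical measures along the blocks $w_j$ belongs to $\cal M$.

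\medskip
{\bf A compact set carrying most values.} Suppose that $K=\bigcup_iK_i$, with each $K_i$ closed and embeddable in $\re^N$, and that $f:X\lo K$ induces an embedding $f^\z$. Every equivariant map to $K^\z$ is of the form $f^\z$. We regard $f$ also as a map on $\Omega$. By the countable sum theorem $\dim K\leq N$, so we may assume that $K\subset\re^{2N+1}$. Put $p=2N+2$ and choose $\epsilon>0$ with
\begin{equation}\label{e7}
N+4p\epsilon<2k\alpha .
\end{equation}

Fix a countable base of $K$. Let $\cal E$ be the countable family of all sets
$$(K_1\cap C_1)\cup\dots\cup(K_n\cap C_n),$$
where $C_1,\dots,C_n$ are pairwise disjoint and each is a finite union of closures of basic sets. Every $E\in\cal E$ is compact and embeds in $\re^N$.

Every Borel probability measure on $K$ gives mass at least $1-\epsilon$ to some $E\in\cal E$. To see this, choose compact subsets of finitely many of the disjoint sets $K_i\setminus\bigcup_{j<i}K_j$, of total mass at least $1-\epsilon$, and enclose them in disjoint sets $C_i$.

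Thus the closed sets $\{\nu\in{\cal M}:\nu(f^{-1}E)\geq1-\epsilon\}$, $E\in\cal E$, cover $\cal M$. By Baire's theorem there are $E\in\cal E$ and a non-empty relatively open set ${\cal O}\subset\cal M$ such that
\begin{equation}\label{e8}
\nu(f^{-1}E)\geq1-\epsilon\qquad\mbox{for all }\nu\in{\cal O}.
\end{equation}
Fix $\mu\in\cal O$.

A {\bf $\rho$-perturbation} of $(\omega,x)\in\Omega$ is a pair $(\omega,x')$ such that $\dist(x'_t,x_t)\leq\rho$ for all $t$, and $x'_t=x_t$ whenever $\omega_t=0$. It belongs to $\Omega$. Let $\theta_n:\Omega\lo\Omega$ be Borel maps sending each point to one of its $\rho$-perturbations. Any weak limit $\nu$ of the measures
\begin{equation}\label{e9}
\frac1n\sum_{t=0}^{n-1}(T^t\circ\theta_n)_*\mu
\end{equation}
is invariant and has $\int\omega_0\,d\nu=\int\omega_0\,d\mu$, so $\nu\in\cal M$. The point $T^t\theta_n(z)$ is a $\rho$-perturbation of $T^tz$, and $\mu$ is invariant. Hence we can fix $\rho>0$ so small that every such limit $\nu$ lies in $\cal O$, whatever the maps $\theta_n$ are.

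\medskip
{\bf Small triods.} Let $\Delta$ be the closed unit disk in the complex plane, and let $Y$ be a triod with three legs of length $1$, numbered modulo $3$. Define $\sigma:\Delta\lo Y$ as follows: if $|\vartheta-2\pi j/3|\leq\pi/3$, send $re^{i\vartheta}$ to the point of leg $j$ at distance $r(1+\cos3\vartheta)/2$ from the center. Then $\sigma(\zeta)\neq\sigma(-\zeta)$ for $|\zeta|=1$.

Every non-empty open subset of $\D$ contains a triod, spanned by three nearby end-points. Cover $\D$ by finitely many open sets of diameter less than $\rho$ and choose a triod in each. We obtain $\rho'>0$ and, for every $a\in\D$, a map $\sigma_a$ from $\Delta$ to the $\rho$-neighborhood of $a$ with
$$\dist(\sigma_a(\zeta),\sigma_a(-\zeta))\geq\rho'\qquad\mbox{for }|\zeta|=1 .$$
Since $f^\z$ is injective and $X$ is compact, there are $R\in\mathbb N$ and $\tau>0$ such that for $x,y\in X$,
\begin{equation}\label{e10}
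\dist(x_0,y_0)\geq\rho'\ \Longrightarrow\ \dist(f(T^tx),f(T^ty))\geq\tau\ \mbox{ for some }|t|\leq R .
\end{equation}

\medskip
{\bf Excursions from $E$.} Extend an embedding $E\lo\re^N$ to a map $h:K\lo\re^N$. By compactness, $E$ has an open neighborhood $O$ such that $a,b\in O$ and $h(a)=h(b)$ imply $\dist(a,b)<\tau$. Take a map $\chi:K\lo[0,1]$ that is positive outside $O$ and whose closed support $A$ misses $E$. Define $e:K\lo\re^p$ by $e(a)=(\chi(a),\chi(a)a)$. If $e(a)=e(b)$, then either $a=b$ or both points lie in $O$. Therefore
\begin{equation}\label{e11}
h(a)=h(b)\mbox{ and }e(a)=e(b)\ \Longrightarrow\ \dist(a,b)<\tau .
\end{equation}

For $z\in\Omega$, let $m_n(z)$ be the maximum, over all $\rho$-perturbations $z'$ of $z$, of the number of $t\in[0,n)$ with $f(T^tz')\in A$. Since $A$ is closed, $m_n$ is upper semicontinuous. The pairs $(z,z')$ attaining the maximum form a Borel set with non-empty compact sections. So there is a Borel map $\theta_n$ choosing a maximizing perturbation \cite[Theorem 18.18]{kechris}.

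For this choice, the measure (\ref{e9}) gives the closed set $f^{-1}A$ the mass $\frac1n\int m_n\,d\mu$. Every weak limit of these measures lies in $\cal O$, and so gives $f^{-1}A$ mass at most $\epsilon$ by (\ref{e8}). Hence $\int m_n\,d\mu\leq2\epsilon n$ for all large $n$.

For $z=(\omega,x)$, let $s_n(z)$ be the number of $t\in[R,n-R)$ with $\omega_t=1$. Then $\int s_n\,d\mu\geq\alpha(n-2R)$. By (\ref{e7}), for large $n$,
$$\int(2ks_n-2pm_n)\,d\mu\geq2k\alpha(n-2R)-4p\epsilon n>Nn .$$
Fix such an $n$ and a point $z=(\omega,x)$ for which $s=s_n(z)$ and $m=m_n(z)$ satisfy
\begin{equation}\label{e12}
2ks>Nn+2pm .
\end{equation}

\medskip
{\bf The contradiction.} The $s$ letters $x_t$ with $t\in[R,n-R)$ and $\omega_t=1$ have altogether $ks$ coordinates $a_1,\dots,a_{ks}\in\D$. For $\zeta\in\Delta^{ks}$, let $x(\zeta)\in X$ be obtained from $x$ by replacing each $a_i$ with $\sigma_{a_i}(\zeta_i)$. Then $(\omega,x(\zeta))$ is a $\rho$-perturbation of $z$. Put
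$$H(\zeta)=\big(h(f(T^tx(\zeta)))\big)_{0\leq t<n}\in\re^{Nn},\qquad
H'(\zeta)=\big(e(f(T^tx(\zeta)))\big)_{0\leq t<n}\in\re^{pn}.$$
The vector $H'(\zeta)$ has at most $pm$ non-zero coordinates. There is a linear map $\lambda:\re^{pn}\lo\re^{2pm}$ that is injective on the set of such vectors: take a Vandermonde matrix, in which any $2pm$ or fewer columns are independent.

The boundary of $\Delta^{ks}$ is a centrally symmetric sphere of dimension $2ks-1$. By (\ref{e12}) and the Borsuk--Ulam theorem, the map $(H,\lambda\circ H')$ takes equal values at some boundary points $\zeta$ and $-\zeta$. Then $H(\zeta)=H(-\zeta)$ and $H'(\zeta)=H'(-\zeta)$, so (\ref{e11}) gives
$$\dist\big(f(T^tx(\zeta)),f(T^tx(-\zeta))\big)<\tau\qquad\mbox{for all }0\leq t<n .$$
But $|\zeta_i|=1$ for some $i$. Hence the letters of $x(\zeta)$ and $x(-\zeta)$ are at least $\rho'$ apart at some position in $[R,n-R)$. This contradicts (\ref{e10}). $\black$

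\end{document}
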